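\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mass}[1]{\mathbb M(#1)}
\newcommand{\hd}{\mathcal H}
\newcommand{\restr}{\mathbin{\llcorner}}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Flatness implies regularity for minimizers of the $h$-mass\\ in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an $\varepsilon$-regularity theorem for mass-minimizing flat chains of any dimension and codimension, with coefficients in a complete normed group that need not be discrete.
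If the support lies in a thin slab and the triangle inequality is linearly strict near the total multiplicity, then in a smaller ball the chain is a single analytic minimal graph.
Neither rectifiability nor any bound on mass or density is assumed.
For groups with compact balls the condition on the norm is also necessary for a locally uniform theorem of this kind.
For the $h$-mass with concave $h$ the theorem holds at multiplicity $g\neq0$ exactly when $h$ is not linear on $[0,|g|]$.
We deduce that, unless $h$ is linear near $0$, minimizers of finite size are analytic outside a closed null set.
\end{abstract}

\section{Introduction}

Marchese and Wirth \cite{MW} identified generalized branched transport \cite{BW} with Plateau's problem for the $h$-mass, that is, for the mass of flat chains whose real coefficients are normed by $h(|\cdot|)$.
That problem makes sense in every dimension (see \cite{DH03,CDMS}), and one would like it to come with the regularity theory of minimal surfaces.
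For networks, regularity is obtained by following individual paths \cite{Xi,BCM}. For surfaces no such decomposition is available, and the general theory needs multiplicities bounded away from zero.
This is so in Allard's theorem \cite{Al} and in the partial regularity theorem of De Pauw and Z\"ust \cite{DZ}.
White \cite{Wh24} determined, for groups with compact balls, exactly when a minimizer that is weakly close to a disc of multiplicity $g$ must be a smooth sheet of multiplicity $g$. His condition forces the group to be discrete, so it fails for every continuous $h$.

In this article we prove the corresponding theorem for general groups (Theorems~\ref{thm:main} and~\ref{thm:converse}). Weak closeness is replaced by flatness of the support, as in Savin's approach to the minimal surface system \cite{Sa}.
The difficulty is that a minimizer may have infinitely many sheets whose multiplicities tend to zero. Smallness of an integral excess cannot exclude them.
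We show instead that the distance to suitable minimal graphs decays superlinearly on domains whose radii stay bounded below, so that the light sheets vanish altogether (Lemmas~\ref{lem:approx} and~\ref{lem:light}).
Section~\ref{sec:consequences} treats concave costs and regularity almost everywhere. We first fix the notions involved.

Let $1\le m<d$, and write points of $\R^d$ as $z=(x,y)\in\R^m\times\R^{d-m}$. Open balls are denoted by $B_r(z)\subset\R^d$ and $B^m_r(x)\subset\R^m$, and the centre is omitted if it is $0$. Let $(G,\|\cdot\|)$ be a complete normed abelian group.

\begin{definition}[Minimizing chains]
\begin{enumerate}
\item A \emph{chain} $T$ is a compactly supported flat $m$-chain with coefficients in $G$ in the sense of \cite{Fl}, with $\mass T+\mass{\partial T}<\infty$. Its mass measure is $\mu(A)=\mass{T\restr A}$.
\item $T$ is \emph{minimizing} in an open set $U$ if $U\cap\spt\partial T=\emptyset$ and $\mass T\le\mass{T+T'}$ for every cycle $T'$ with compact support in $U$.
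\item A point of $U\cap\spt T$ is \emph{regular} if near it $T$ is an embedded real-analytic minimal submanifold with constant multiplicity. Otherwise it is \emph{singular}.
\item Let $\varepsilon\le\frac14$. A chain without boundary in $B_r(z)$ is \emph{$\varepsilon$-flat} in $B_r(z)$ if $B_r(z)\cap\spt T$ lies within distance $\varepsilon r$ of an oriented $m$-plane $P\ni z$.
The orthogonal projection of $T\restr B_r(z)$ to $P$ then has a constant multiplicity $g\in G$ on $P\cap B_{3r/4}(z)$, called the \emph{total multiplicity}.
\item A \emph{concave cost} is a concave nondecreasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$ and $h\not\equiv0$. The \emph{$h$-mass} is the mass for $G=\R$ with $\|g\|=h(|g|)$.
\end{enumerate}
\end{definition}

\begin{definition}[Cohesive multiplicities]
Let $0<\kappa\le1$. An element $g\in G\setminus\{0\}$ is \emph{$\kappa$-cohesive} if
\begin{equation}\label{eq:cohesive}
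\|a\|+\|b\|\ge\|a+b\|+\kappa\min\{\|a\|,\|b\|\}\qquad\text{whenever }\|a+b-g\|\le\kappa\|g\|\,.
\end{equation}
It is \emph{cohesive} if it is $\kappa$-cohesive for some $\kappa$.
\end{definition}

\begin{remark}[Cohesion and flatness]\label{rem:cohesion}
\begin{enumerate}
\item If $g$ is $\kappa$-cohesive and $\|g'-g\|\le\kappa\|g\|/3$, then $g'$ is $\kappa/3$-cohesive.
\item White's condition asks that each nontrivial splitting of $g$ cost a fixed amount. Cohesion only asks for a cost proportional to the lighter part.
\item For $h(t)=t^\alpha$ with $0<\alpha<1$, an optimal triple junction with one very light branch is arbitrarily close in mass to a segment. Hence flatness cannot be replaced by weak closeness in the next theorem.
\end{enumerate}
\end{remark}

\begin{theorem}[Flatness implies regularity]\label{thm:main}
There are $\varepsilon_1,C>0$, depending only on $d$ and $\kappa$, with the following property.
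Let $T$ be minimizing and $\varepsilon$-flat in $B_r(z)$, with $\varepsilon\le\varepsilon_1$, plane $P$ and total multiplicity $g$.
If $g$ is $\kappa$-cohesive, then in $B_{r/4}(z)$ the chain $T$ equals $g$ times the graph over $P$ of a real-analytic solution $u$ of the minimal surface system, and
\[
r^{-1}|u|+|Du|+r|D^2u|\le C\varepsilon\,.
\]
If $g=0$, then $T$ vanishes in $B_{r/4}(z)$.
\end{theorem}

\begin{theorem}[Necessity of cohesion]\label{thm:converse}
Assume that closed balls in $G$ are compact. For $g\in G\setminus\{0\}$ the following are equivalent.
\begin{enumerate}
\item $g$ is cohesive.
\item There is $\varepsilon>0$ such that every chain that is minimizing and $\varepsilon$-flat in $B_2$, with a total multiplicity $g'$ satisfying $\|g'-g\|\le\varepsilon$, equals in $B_{1/2}$ a $C^1$ graph over $P$ with multiplicity $g'$.
\end{enumerate}
\end{theorem}

For confined surfaces, Colding and Minicozzi \cite{CM} proved volume doubling of stationary integral varifolds in a thin slab. Jiang and Xie \cite{JX} combined this with a squeezing argument to bound the mass of confined area-minimizing integral currents. For $G=\mathbb Z$ and $g=1$ they then obtain regularity from Allard's theorem.
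Our initial mass bound follows the same pattern. The step from there to regularity is the new part.

Both theorems are proved in Section~\ref{sec:regularity}. Theorem~\ref{thm:main} rests on two lemmas in which $T$ is compared with minimal surfaces rather than planes, a device used for integral varifolds in \cite{BDF}. They involve a small constant $\varepsilon_0=\varepsilon_0(d,\kappa)$.

\begin{definition}[Normalized chains and reference surfaces]
\begin{enumerate}
\item A chain is \emph{normalized} if it is supported in $\{|y|\le\varepsilon_0\}$, is minimizing in $\{|x|<\frac32,\ |y|<1\}$, and its projection to $\R^m$ has on $B^m_{3/2}$ a $\kappa$-cohesive multiplicity $g$ with $\|g\|=1$.
\item A \emph{reference surface} is the graph $M$ over $\R^m$ of a map $u\in C_c^\infty(B^m_1;\R^{d-m})$ with $\|u\|_*\le\varepsilon_0$, where $\|\cdot\|_*$ is the $C^{4,1/2}$-norm.
\item For $|y|<1$ let $\pi(z)=(\bar x(z),u(\bar x(z)))$ be the point of $M$ nearest to $z$, and let $\eta(z)=z-\pi(z)$. We set
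\[
Z_R=\{|y|<1,\ |\bar x|<R\}\,,\qquad M_R=M\cap Z_R\,,\qquad D_p(M,R)=\int_{Z_R}|\eta|^p\d\mu\quad(p=1,2)\,.
\]
\end{enumerate}
\end{definition}

In both lemmas $T$ is normalized, $\frac12\le R-\rho<R\le1$, and $M$ is a reference surface such that $M_R$ is minimal. The constants $C,N$ depend only on $d$ and $\kappa$.

\begin{lemma}[Approximation by a better minimal graph]\label{lem:approx}
Let $H=D_2(M,R)$ satisfy $\|u\|_*+C\rho^{-N}H^{1/2}\le\varepsilon_0$. Then there is a reference surface $M'$, the graph of $u'$, such that $M'_{R-\rho}$ is minimal and
\[
\|u'-u\|_*\le C\rho^{-N}H^{1/2}\,,\qquad D_1(M',R-\rho)\le C\rho^{-N}H(1+|\log H|)\,.
\]
\end{lemma}

\begin{lemma}[Decay of the light sheets]\label{lem:light}
With $\sigma=\frac1{40m}$ we have $D_2(M,R-\rho)\le C\rho^{-N}D_1(M,R)^{1+\sigma}$.
\end{lemma}

For one smooth sheet, $D_2$ is of the order of $D_1^2$. A light sheet at a fixed distance from $M$, however, contributes to $D_1$ and to $D_2$ in proportion to its weight. Lemma~\ref{lem:light} says that such sheets cannot account for $D_1$.

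\section{Proof of main lemmas}\label{sec:lemmas}

We identify an $m$-plane $S$ with the orthogonal projection onto it. We write $\nabla_S=S\nabla$, $\div_SX=\tr(S\,DX)$, $\Delta_S=\div_S\nabla$, and $J_S\Phi$ for the Jacobian of $\Phi$ along $S$. The following facts about a chain $T$ are standard.
\begin{enumerate}
\item[(F1)] There is an $m$-varifold $V$, that is, a Radon measure on pairs $(z,S)$, with weight $\mu$ and
\[
\mass{\Phi_\#(T\restr A)}\le\int_AJ_S\Phi\d V\qquad\text{for all smooth $\Phi$ and Borel sets $A$.}
\]
In particular $V$ is stationary wherever $T$ is minimizing: $\int\div_SX\d V=0$ for compactly supported $X$.
\item[(F2)] Let $\varphi$ be Lipschitz, and smooth on an open set $O$ disjoint from $\spt\partial T$. The mass $\ell(t)$ of $\partial(T\restr\{\varphi<t\})$ in $O$ satisfies $\int\chi\ell\d t\le\int_O\chi(\varphi)|\nabla_S\varphi|\d V$ for all Borel functions $\chi\ge0$.
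\item[(F3)] A flat $m$-chain of finite mass in $\R^m$ is given by an integrable multiplicity $\theta:\R^m\to G$. For each $g\in G$, the total variation of $\|\theta-g\|$ in an open set is at most the mass of the boundary there. In particular $\theta$ is locally constant off the boundary.
\end{enumerate}
For (F3) see \cite{DH14}. For (F1) and (F2), take polyhedral chains $P_j$ with summable flat distances to $T$ and $\mass{P_j}\to\mass T$, and let $V$ be a subsequential limit of their varifolds.
Restrictions of $P_j$ to almost all boxes and sublevel sets converge to those of $T$ (see \cite{Fl} and the appendix of \cite{Wh24}).
So both inequalities pass to the limit by lower semicontinuity and Fatou's lemma. A Borel set is approximated in $\mu$-measure by finite unions of boxes.

From now on $C,c,N$ are positive constants depending only on $d$ and $\kappa$. Those multiplying a power of $\varepsilon_0$ do not depend on $\varepsilon_0$.
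We write $O(b)$ for a quantity bounded by $Cb$, and $a\lesssim b$ or $a=O_\rho(b)$ for $|a|\le C\rho^{-N}b$. Vector fields and deformations are tacitly cut off in $y$, away from $\spt T$.

Let $M$ be a reference surface and $\Pi$ the projection onto its tangent space at $\pi(z)$. Define the \emph{tilt} $\tau\ge0$ by $\tau^2=\tr(S\Pi^\perp)=\tr(\Pi S^\perp)$. Then
\[
S=\Pi+O(\tau)\,,\qquad\Pi S\Pi=\Pi+O(\tau^2)\,,\qquad|S\eta|\le\tau|\eta|\,,\qquad\nabla|\eta|^2=2\eta\,.
\]
Let $W_\eta$ be the Weingarten map in the normal direction $\eta$, extended by zero to the normal space. We have $|W_\eta|\le C\varepsilon_0|\eta|$ and
\begin{equation}\label{eq:Dpi}
D\pi=(I-W_\eta)^{-1}\Pi=\Pi+W_\eta+O(|W_\eta|^2)\,.
\end{equation}
If $M_R$ is minimal, then $\tr W_\eta=0$ on $Z_R$. Since $D\eta=I-D\pi$, it follows that
\begin{equation}\label{eq:diveta}
\div_S\eta=\tau^2+O(\varepsilon_0|\eta|)\ \text{ everywhere,}\qquad\div_S\eta=\tau^2+O(|\eta|\tau^2+|\eta|^2)\ \text{ on }Z_R\,.
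\end{equation}
For $\delta>0$ put $\omega=(\delta^2+|\eta|^2)^{1/2}$. From $\Delta_S\omega=\omega^{-1}\div_S\eta-\omega^{-3}|S\eta|^2$ we get
\begin{equation}\label{eq:omega}
\Delta_S\omega\ge\frac{\delta^2\tau^2}{\omega^3}-C\varepsilon_0\ \text{ everywhere,}\qquad\Delta_S\omega\ge\frac{\delta^2\tau^2}{\omega^3}-C(\tau^2+|\eta|)\ \text{ on }Z_R\,.
\end{equation}
We need three auxiliary estimates.

\begin{lemma}[Squeezing]\label{lem:squeeze}
Let $M_R$ be minimal, let $k$ be smooth with $0\le k\le1$, and put $\Phi(z)=z-k(z)\eta(z)$ and $\gamma=|\eta||\nabla_Sk|$. Then on $Z_R$
\[
J_S\Phi\le(1+C|\eta|^2+2\tau\gamma+\gamma^2)^{m/2}\,.
\]
In particular $J_S\pi\le1+C_0|\eta|^2$ on $Z_R$ for some $C_0=C_0(d)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Dpi}, the tangential part of $D\Phi\,v$ is $(\Pi+kW_\eta+O(|\eta|^2))v$, and its normal part is $(1-k)\Pi^\perp v-\eta\,\partial_vk$. Summing over an orthonormal basis $v_i$ of $S$ and using $\tr W_\eta=0$ gives
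\[
\sum_i|D\Phi\,v_i|^2\le m-\tau^2+Ck|\eta|\tau^2+C|\eta|^2+(1-k)^2\tau^2+2\tau\gamma+\gamma^2\,.
\]
The constant in the third term is $O(\varepsilon_0)$, and $1-(1-k)^2\ge k$, so the terms with $\tau^2$ have a nonpositive sum. The inequality of arithmetic and geometric means concludes the proof.
\end{proof}

Let $T$ be normalized and $M_R$ minimal. For a Borel set $A$ let $g_A:M\to G$ be the multiplicity of $\pi_\#(T\restr A)$. It is additive in $A$.
Moreover $g_A+g_{A^c}=g$ on $M_1$ by (F3), because $\pi$ is the orthogonal projection to $\R^m$ where $|x|>\frac54$.
Put $\tilde\mu=(1+C_0|\eta|^2)\mu$, and let $\nu_A$ be the density of the absolutely continuous part of $\pi_\#(\tilde\mu\restr A)$ with respect to $\hd^m\restr M$. By (F1) and Lemma~\ref{lem:squeeze},
\begin{equation}\label{eq:density}
\|g_A\|\le\nu_A\qquad\text{and}\qquad e:=\nu_A+\nu_{A^c}-1\ge0\qquad\text{a.e.\ on }M_R\,.
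\end{equation}
For $r\le R$ the \emph{excess} $E(r)=\tilde\mu(Z_r)-\hd^m(M_r)$ is the sum of $\int_{M_r}e\d\hd^m$ and the mass of the singular part of $\pi_\#\tilde\mu$ in $M_r$.

\begin{lemma}[Tilt and excess]\label{lem:excess}
Let $0<\rho<R\le1$ and $H=D_2(M,R)$. Then
\begin{equation}\label{eq:excess}
\int_{Z_{R-\rho}}\tau^2\d V\lesssim H\,,\qquad\mu(Z_{R-\rho})\le\|g\|\hd^m(M_{R-\rho})+O_\rho(H)\,,
\end{equation}
and hence $E(R-\rho)\lesssim H$. Furthermore, for every Borel set $A$,
\begin{equation}\label{eq:split}
\kappa\min\{\nu_A,\nu_{A^c}\}\le e\qquad\text{a.e.\ on }M_R\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi$ be a cutoff function of $\bar x$ that equals $1$ on $Z_{R-\rho/2}$ and vanishes outside $Z_R$. Testing stationarity with $\varphi^2\eta$ and using \eqref{eq:diveta} gives
\[
\int\varphi^2\tau^2\d V\le C\int\varphi^2|\eta|^2+\varphi\tau|\eta||\nabla\varphi|\d V\,.
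\]
This yields the tilt estimate, even on $Z_{R-\rho/2}$.

Next apply Lemma~\ref{lem:squeeze} with a cutoff $k$ that equals $1$ on $Z_{R-\rho}$ and vanishes outside $Z_{R-\rho/2}$. Then $\Phi_\#(T\restr Z_{R-\rho})$ has mass $\|g\|\hd^m(M_{R-\rho})$, and $J_S\Phi\le1+O_\rho(|\eta|^2+\tau^2)$. So $\mass T\le\mass{\Phi_\#T}$ and (F1) give the second estimate.

Finally, \eqref{eq:cohesive} yields
\[
e\ge(\nu_A-\|g_A\|)+(\nu_{A^c}-\|g_{A^c}\|)+\kappa\min\{\|g_A\|,\|g_{A^c}\|\}\,,
\]
which implies \eqref{eq:split}.
\end{proof}

For $K=0$ and $M=\R^m$ the next lemma is a pointwise form of the doubling principle of \cite{CM}. The term with $K$ will compensate the forces exchanged between the light sheets and the heavy one.

\begin{lemma}[Barrier]\label{lem:barrier}
For every $K\ge0$ there are $\Lambda,n,C$, depending only on $d$ and $K$, such that the following holds if $\varepsilon_0$ is small in terms of $d$ and $K$. For a reference surface, $0<\delta\le\varepsilon_0$ and $R\le1$, put
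\[
\psi=|\bar x|^2-K\omega-\Lambda|\eta|^2\,,\qquad f=(R^2-\psi)_+^n\,.
\]
On $\{|y|\le\varepsilon_0\}$ the function $f$ vanishes for $|x|\ge\frac54$ and satisfies $f\ge(R^2-|\bar x|^2)_+^n$, and for all $S$
\[
\div_S(f\nabla\psi)\le-f-Kf\frac{\delta^2\tau^2}{\omega^3}+C\one_{Z_{1/8}}\,.
\]
\end{lemma}
\begin{proof}
Let $\tau_0=\frac1{20(K+1)}$, $2\Lambda\tau_0^2=2m+3$ and $n=128(2m+3)$. For small $\varepsilon_0$ the claims on $f$ are clear, and $R^2-\psi\le2$. By \eqref{eq:diveta} and \eqref{eq:omega},
\[
\div_S(f\nabla\psi)\le f\Big(\Delta_S\psi-\frac n2|\nabla_S\psi|^2\Big)\le f\Big(2m+2-2\Lambda\tau^2-\frac n2|\nabla_S\psi|^2-K\frac{\delta^2\tau^2}{\omega^3}\Big)\,.
\]
This suffices if $\tau\ge\tau_0$ or $|\bar x|<\frac18$. In the remaining case note that $\nabla\psi=\nabla|\bar x|^2-(K/\omega+2\Lambda)\eta$. The first vector is tangent to $M$ and has length at least $\frac32|\bar x|$. The second is normal and has length at most $K+1$. Thus
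\[
|\nabla_S\psi|\ge\tfrac3{16}(1-\tau_0^2)^{1/2}-(K+1)\tau_0\ge\tfrac18\,,
\]
which again suffices.
\end{proof}

In the next two proofs we lose a fixed multiple of $\rho$ in the radius. This is corrected by renaming $\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
If $H=0$ take $M'=M$. Otherwise $0<H\le1$. By Lemma~\ref{lem:excess},
\begin{equation}\label{eq:projected}
|\pi_\#\mu-\hd^m|(M_{R-\rho})\lesssim H\,.
\end{equation}

\emph{Step 1.} We replace $T$ by a single-valued function. Define $\xi(z)\in\R^{d-m}$ by $\Pi^\perp(0,\xi)=\eta$, so that $|\xi|\le2|\eta|\le1$ on $\spt T$.
Disintegrate $\tilde\mu\restr Z_{R-\rho}$ along $\pi$ as $\int\mu_q\d\hd^m(q)$ plus a measure with singular projection. The latter has mass at most $E(R-\rho)$.
Let $w_i(x)$ be the smallest median of the component $\xi_i$ with respect to $\mu_q$, where $q=(x,u(x))$. Applying \eqref{eq:split} to the sets $\{\xi_i<t\}$ with rational $t$, we find for almost every $q$
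\[
\int|\xi_i-w_i(x)|\d\mu_q=\int_{-1}^1\min\big\{\mu_q(\xi_i<t),\,\mu_q(\xi_i\ge t)\big\}\d t\le\frac{2e(q)}\kappa\,.
\]
Together with \eqref{eq:projected} and the Cauchy--Schwarz inequality this gives
\begin{equation}\label{eq:w}
\int_{Z_{R-\rho}}|\xi-w(\bar x)|\d\mu\lesssim H\,,\qquad\int_{B^m_{R-\rho}}|w|\d x\lesssim H^{1/2}\,.
\end{equation}

\emph{Step 2.} Let $F(p)=\det(I+p^Tp)^{1/2}$, and let $L\varphi=\div(D^2F(Du)D\varphi)$ be the linearized minimal surface operator. We claim
\begin{equation}\label{eq:linear}
\Big|\int w\cdot L\varphi\d x\Big|\lesssim H\|\varphi\|_{C^2}\qquad\text{for all }\varphi\in C_c^\infty(B^m_{R-\rho};\R^{d-m})\,.
\end{equation}
Assume $\|\varphi\|_{C^2}=1$. Consider the normal field $\zeta=\Pi^\perp(0,\varphi)$ on $M$, an orthonormal tangent frame $e_i$, and
\[
X(z)=\sum_i\big\langle\nabla^\perp_{e_i}\zeta(\pi(z)),\eta(z)\big\rangle\,e_i(\pi(z))\,.
\]
The field $X$ does not depend on the frame. By \eqref{eq:Dpi}, and since $\div_M\zeta=0$ by minimality and $\Pi^\perp D\eta=\Pi^\perp$,
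\begin{align*}
\div_S(\zeta\circ\pi)&=\sum_i\langle Se_i,\nabla^\perp_{e_i}\zeta\rangle-\tr(W_\eta W_\zeta)+O(|\eta|^2+\tau^2)\,,\\
\div_SX&=\sum_i\langle Se_i,\nabla^\perp_{e_i}\zeta\rangle+\langle\eta,\Delta^\perp\zeta\rangle+O(|\eta|^2+\tau^2)\,.
\end{align*}
Thus $\div_S(X-\zeta\circ\pi)=\langle\eta,\mathcal J\zeta\rangle+O(|\eta|^2+\tau^2)$, where $\mathcal J$ is the Jacobi operator of $M$.
Both $\mathcal J$ and $L$ represent the second variation of area, so $\langle\eta,\mathcal J\zeta\rangle=\xi\cdot(L\varphi/F(Du))(\bar x)$. Stationarity and \eqref{eq:excess} give
\[
\Big|\int\xi\cdot\frac{L\varphi}{F(Du)}(\bar x)\d\mu\Big|\lesssim H\,.
\]
By \eqref{eq:w} we may replace $\xi$ by $w(\bar x)$. By \eqref{eq:projected} we may then replace $\bar x_\#\mu$ by $F(Du)\d x$. This proves \eqref{eq:linear}.

\emph{Step 3.} We find $v$ with $Lv=0$ in $B^m_{R-2\rho}$ and
\begin{equation}\label{eq:v}
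\int_{B^m_{R-2\rho}}\min\{|w-v|,1\}\d x\lesssim H(1+|\log H|)\,,\qquad\|v\|_{C^{4,1/2}(B^m_{R-3\rho})}\lesssim H^{1/2}\,.
\end{equation}
By \eqref{eq:linear} and the Hahn--Banach theorem, $Lw=\sum_{|\beta|\le2}\partial^\beta\sigma_\beta$ in $B^m_{R-\rho}$, for measures $\sigma_\beta$ of mass $O_\rho(H)$.
Write $L$ in the form $\sum_{|\beta|\le2}\partial^\beta(a_\beta\,\cdot)$ and mollify at a very small scale. The commutators of the mollifier with the $a_\beta$, applied to $w$, tend to zero in $L^1$. Hence there are smooth $w'$ and $\sigma'_\beta\in C_c^\infty(B^m_1)$ such that
\[
Lw'=\sum_{|\beta|\le2}\partial^\beta\sigma'_\beta\ \text{ in }B^m_{R-2\rho}\,,\qquad\|w'-w\|_{L^1(B^m_{R-2\rho})}+\sum_\beta\|\sigma'_\beta\|_{L^1}\lesssim H\,.
\]
On the torus $\R^m/8\mathbb Z^m$ let $\tilde L=L-c_0$, where $c_0\ge0$ is a fixed smooth function that vanishes on $B^m_1$ but not identically. As $L$ is close to the Laplacian, $\tilde L^{-1}:L^2\to W^{2,2}$ is bounded.

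The operators $\tilde L^{-1}\partial^\beta$, $|\beta|\le2$, are of weak type $(1,1)$ with a uniform constant. Indeed, they are bounded on $L^2$, so by the Calder\'on--Zygmund theorem \cite[Ch.\,II]{St} it is enough to verify H\"ormander's condition.
Let $Q$ be a cube of side $l$, and let $|k|\le1$ be supported in $2^{i+1}Q\setminus2^iQ$ with $i\ge1$. Then $\phi=\tilde L^{-1}k$ solves $\tilde L\phi=0$ in $2^iQ$, and $\|\phi\|_{W^{2,2}}\le C|2^iQ|^{1/2}$.
Interior estimates for the system solved by $(\phi,D\phi,D^2\phi)$ bound the gradient of this triple on $Q$ by $C(2^il)^{-1}$. So $\partial^\beta\phi$ oscillates by at most $C2^{-i}$ on $Q$. Summing over $i$ gives H\"ormander's condition in its dual form.

Consequently $w''=\tilde L^{-1}\sum\partial^\beta\sigma'_\beta$ satisfies $|\{|w''|>t\}|\lesssim H/t$ for all $t>0$. Set $v=w'-w''$. Then $Lv=0$ in $B^m_{R-2\rho}$, and integration in $t$ gives the first part of \eqref{eq:v}.
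Also $\|v\|_{L^{1/2}(B^m_{R-2\rho})}\lesssim H^{1/2}$ by \eqref{eq:w}. The second part follows from Schauder estimates and the interior $L^p$--$L^\infty$ estimate, which holds for every $p>0$.

\emph{Step 4.} The minimal surface operator applied to $u+v$ has $C^{2,1/2}$-norm $O_\rho(H)$ on $B^m_{R-3\rho}$. Its linearization with Dirichlet conditions is uniformly invertible near $0$. The inverse function theorem therefore gives a solution $\tilde u$ of the minimal surface system on this ball with
\[
\|\tilde u-u-v\|_{C^{4,1/2}}\lesssim H\,.
\]
Put $u'=u+\vartheta(\tilde u-u)$, with a cutoff $\vartheta\in C_c^\infty(B^m_{R-3\rho})$ equal to $1$ on $B^m_{R-4\rho}$. Then $\|u'-u\|_*\lesssim H^{1/2}$.
If $C$ and $N$ in the hypothesis are large enough, then $M'$ is a reference surface and $\|u'-u\|_*\le c\rho$. So the cylinder of radius $R-6\rho$ for $M'$ is contained in the cylinder $Z_{R-5\rho}$ for $M$.

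For $|x|<R-5\rho$ write $\Pi(0,v(x))=(b,Du(x)b)$, where $|b|\le|v(x)|$. The point
\[
(x,u(x))+\Pi^\perp(0,v(x))=\big(x-b,\ u(x)-Du(x)b+v(x)\big)
\]
is within $O_\rho(H)$ of $(x-b,u'(x-b))\in M'$, by Taylor's formula. Therefore
\[
\dist(z,M')\le\min\{|\xi(z)-v(\bar x(z))|,1\}+O_\rho(H)\qquad\text{on }Z_{R-5\rho}\cap\spt T\,.
\]
We integrate with respect to $\mu$ and conclude by \eqref{eq:projected}, \eqref{eq:w} and \eqref{eq:v}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Abbreviate $D=D_1(M,R)$, $\delta=D^{1/(10m)}$ and $s=\delta^{1/4}=D^\sigma$. Since $D_2(M,R)\le D$, there is nothing to prove unless $0<s\le\varepsilon_0\rho$, which we assume.

\emph{Step 1.} We show that thin tubes around $M$ carry a multiplicity close to $g$, except over a very small set.
Let $t\in\{\delta^2,\delta,3\delta\}$. Then $\mu(Z_R\cap\{|\eta|>\frac23t\})\le CD/t$. By (F2) there is $t'\in(\frac23t,t)$ such that $\partial(T\restr\{|\eta|<t'\})$ has mass at most $CD/t^2$ in $Z_R$.
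Call the three resulting tubes $A_0\subset A_1\subset A_2$, and put $v=\sum_i\|g_{A_i}-g\|$. Note that $\|g_{A_i}-g\|=\|g_{A_i^c}\|$. So \eqref{eq:density} and (F3) give $\|v\|_{BV(M_R)}\le CD\delta^{-4}$.
With $Y=M_R\cap\{v>\kappa/2\}$, the Sobolev inequality yields
\begin{equation}\label{eq:bad}
\int_Y(1+v)\d\hd^m\le C\int_{M_R}v^{1+1/m}\d\hd^m\le C(D\delta^{-4})^{1+1/m}\le C\delta^2D\,.
\end{equation}

\emph{Step 2.} We estimate the height and the tilt in the tube $A=\{|\eta|\le4\delta\}$.
Outside $Y$ we have $\nu_{A_0}\ge\frac12$. Then \eqref{eq:split} shows that either $\nu_{A_0^c}\le e/\kappa$ or $e\ge\kappa/2$. As $\nu_{A_0^c}\le1+e$ everywhere, in both cases $\nu_{A_0^c}\le3e/\kappa$. Hence
\begin{equation}\label{eq:outside}
\mu(Z_r\cap\{|\eta|\ge\delta^2\})\le\tfrac3\kappa E(r)+C\delta^2D\qquad\text{for }r\le R\,.
\end{equation}
For $r=R-\rho$ the right-hand side is $O_\rho(D)$. Splitting $A$ at $|\eta|=\delta^2$ we obtain
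\begin{equation}\label{eq:tubeheight}
\int_{Z_{R-\rho}\cap A}|\eta|^2\d\mu\lesssim\delta^2D\,.
\end{equation}
Let $\varphi$ be a cutoff function of $\bar x$ that equals $1$ on $Z_{R-2\rho}$ and vanishes outside $Z_{R-\rho}$. Test stationarity with $\varphi\nabla\omega-(\omega-\delta)\nabla\varphi$. Since $0\le\omega-\delta\le|\eta|$,
\[
\int\varphi\,\Delta_S\omega\d V=\int(\omega-\delta)\Delta_S\varphi\d V\lesssim D\,.
\]
By \eqref{eq:omega} and \eqref{eq:excess} this implies
\begin{equation}\label{eq:tubetilt}
\int_{Z_{R-2\rho}\cap A}\tau^2\d V\lesssim\delta D\,.
\end{equation}

\emph{Step 3.} We show that the light sheets leave the tube at a definite angle on average. Define the measures
\[
\lambda_1=\mu\restr\{\delta\le|\eta|\le2\delta\}\,,\qquad\lambda_2(O)=\int_{O\cap\{3\delta\le|\eta|\le4\delta\}}\tau^2\d V\,.
\]
We claim that for some $C_1=C_1(d)$ and all $0<r\le R-3\rho$,
\begin{equation}\label{eq:angle}
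\kappa\lambda_1(Z_r)\le C_1\lambda_2(Z_{r+s})+O_\rho(s\delta D)\,.
\end{equation}
Use Lemma~\ref{lem:squeeze} with $k=\varphi\,\chi(|\eta|/\delta)$. Here $\varphi=1$ on $Z_r$, $\varphi=0$ outside $Z_{r+s}$ and $|\nabla\varphi|\le C/s$, while $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$.
Then $\Phi=\pi$ on $Z_r\cap A_2$, and $\Phi$ is the identity outside $Z_{r+s}\cap A$. On the latter set $\gamma\le C|\eta|/s+C\tau\one_{\{|\eta|\ge3\delta\}}\le C$, so
\[
J_S\Phi\le1+C_1\tau^2\one_{\{|\eta|\ge3\delta\}}+C\Big(\frac{\tau|\eta|}s+\frac{|\eta|^2}{s^2}\Big)\,.
\]
By \eqref{eq:tubeheight} and \eqref{eq:tubetilt}, the integral of the last term is $O_\rho(\delta^{3/2}D/s+\delta^2D/s^2)=O_\rho(s\delta D)$. Minimality thus gives
\begin{equation}\label{eq:compare}
\mu(Z_r\cap A_2)\le\int_{M_r}\|g_{A_2}\|\d\hd^m+C_1\lambda_2(Z_{r+s})+O_\rho(s\delta D)\,.
\end{equation}
Let $A'=A_2\setminus A_1$, so that $\|g_{A'}\|\le v$. Outside $Y$ we have $\|g_{A_2}-g\|\le\kappa$ and $\|g_{A'}\|\le\frac12\le\|g_{A_1}\|$. Using \eqref{eq:cohesive} outside $Y$ and the triangle inequality on $Y$, we find
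\[
\|g_{A_2}\|\le\|g_{A_1}\|+(1-\kappa)\|g_{A'}\|+v\one_Y\,.
\]
By \eqref{eq:density}, \eqref{eq:bad} and \eqref{eq:tubeheight}, the integral in \eqref{eq:compare} is therefore at most
\[
\mu(Z_r\cap A_1)+(1-\kappa)\mu(Z_r\cap A')+O_\rho(\delta^2D)\,.
\]
Since $\lambda_1\le\mu\restr A'$, this proves \eqref{eq:angle}.

\emph{Step 4.} Take $\psi$ and $f$ from Lemma~\ref{lem:barrier}, with $K=600C_1/\kappa$ and radius $R'=R-4\rho$. We first insert the weight $f$ into \eqref{eq:angle}.
By \eqref{eq:tubetilt} and \eqref{eq:angle}, both $\lambda_2(Z_{R-2\rho})$ and $\lambda_1(Z_{R-3\rho})$ are $O_\rho(\delta D)$.
Let $f_0(r)=(R'^2-r^2)_+^n$. On $A$ the function $f$ differs from $f_0(|\bar x|)$ by $O(\delta)$ and vanishes outside $Z_{R-3\rho}$. Shifting the argument of $f_0$ by $s$ changes it by $O(s)$. Integrating \eqref{eq:angle} against $-f_0'(r)\d r$ thus gives
\begin{equation}\label{eq:weighted}
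\kappa\int f\d\lambda_1\le C_1\int f\d\lambda_2+O_\rho(s\delta D)\,.
\end{equation}

Now we test stationarity with $bf\nabla\psi$. Here $b$ is a smooth nondecreasing function of $|\eta|$ that vanishes for $|\eta|\le\delta$, equals $1$ for $|\eta|\ge2\delta$, and has slope at most $2/\delta$.
The normal part of $\nabla\psi$ is a negative multiple of $\nabla|\eta|$. Therefore, where $f\neq0$,
\[
\langle\nabla_S|\eta|,\nabla\psi\rangle\le\big|\nabla|\bar x|^2\big|\le4\,.
\]
Moreover $\delta^2/\omega^3\ge1/(71\delta)$ on $A$. Lemma~\ref{lem:barrier} now yields
\[
\int bf\d\mu\le C\mu(Z_{1/8}\cap\{|\eta|>\delta\})+\frac1\delta\Big(8\int f\d\lambda_1-\frac K{71}\int f\d\lambda_2\Big)\,.
\]
By \eqref{eq:weighted} and the choice of $K$, the last term is at most $O_\rho(sD)$. For the first term we use \eqref{eq:outside}, Lemma~\ref{lem:excess} with the radii $\frac18$ and $\frac14$, and the bound $f\ge c$ on $Z_{1/4}$:
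\[
\mu(Z_{1/8}\cap\{|\eta|>\delta\})\le CD_2(M,\tfrac14)+C\delta^2D\le C\varepsilon_0^2\int bf\d\mu+C\delta D\,.
\]
For small $\varepsilon_0$ the integral on the right is absorbed, and $\int bf\d\mu\lesssim sD$. Finally $f\ge c\rho^n$ on $Z_{R-5\rho}$, so
\[
D_2(M,R-5\rho)\le2\delta D+\mu(Z_{R-5\rho}\cap\{|\eta|>2\delta\})\lesssim sD=D^{1+\sigma}\,.\qedhere
\]
\end{proof}

\section{Regularity of flat minimizers}\label{sec:regularity}

We first bound the mass, which makes the initial value of $D_2$ small. We then alternate the two main lemmas in an iteration of De Giorgi type.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $B_r(z)=B_2$ and $P=\R^m$. If $g\neq0$ we also assume $\|g\|=1$, after multiplying the norm by a constant.
Replace $T$ by $T\restr B_t$, for some $t\in(1.9,2)$ at which the boundary has finite mass. If $g\neq0$ and $2\varepsilon_1\le\varepsilon_0$, this chain is normalized.

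Let $M^0=\R^m$. The proof of \eqref{eq:excess} used no property of $g$, so that estimate is also valid for $g=0$. Stationarity, Lemma~\ref{lem:barrier} with $K=0$ and $R=1$, and \eqref{eq:excess} give
\[
\mu(Z_{3/4})\le C\mu(Z_{1/8})\le C\|g\|+C\varepsilon^2\mu(Z_{1/4})\,.
\]
Hence $\mu(Z_{3/4})\le C\|g\|$ if $\varepsilon_1$ is small. This settles the case $g=0$. Otherwise we have $D_2(M^0,\frac34)\le C_2\varepsilon^2$.

Let $R_j=\frac58+2^{-j-3}$. Suppose that $M^j$, the graph of $u_j$, is a reference surface that is minimal over $B^m_{R_j}$, and put $H_j=D_2(M^j,R_j)$.
Apply Lemma~\ref{lem:approx} and then Lemma~\ref{lem:light}, both with $\rho=\frac12(R_j-R_{j+1})$. As long as $\|u_j\|_*+C2^{Nj}H_j^{1/2}\le\varepsilon_0$, this produces $M^{j+1}$ with
\[
\|u_{j+1}-u_j\|_*\le C2^{Nj}H_j^{1/2}\,,\qquad H_{j+1}\le C2^{Nj}H_j^{1+\sigma/2}\,.
\]
Let $\beta=\max\{2^{2N/\sigma},4^{N+1}\}$. If $\varepsilon_1$ is small, then by induction the construction never stops, and
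\[
H_j\le C_2\varepsilon^2\beta^{-j}\,,\qquad\|u_{j+1}-u_j\|_*\le C\varepsilon2^{-j}\,.
\]
So $u_j$ converges in $C^{4,1/2}$ to a map $u$ with $\|u\|_*\le C\varepsilon$. It solves the minimal surface system in $B^m_{5/8}$ and is therefore analytic there.
Since $H_j\to0$, the support of $\mu$ in $\{|x|<\frac35\}$ lies in the graph of $u$. Over $B^m_{1/2}$ the chain $T$ thus coincides with its projection to this graph, which has multiplicity $g$.
\end{proof}

For the converse we show that merging two parallel sheets forces an extra cost proportional to the lighter one.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The first statement implies the second by Theorem~\ref{thm:main} and Remark~\ref{rem:cohesion}.
Assume the second, and let $a+b=g'$ with $\|g'-g\|\le\varepsilon$. Put $\lambda=\min\{\|a\|,\|b\|\}$.
Let $T_0$ be the sum of the disc $B^m_2$ with multiplicity $a$ and its translate by $\varepsilon$ in the direction $y_1$ with multiplicity $b$.

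Since balls in $G$ are compact, the compactness theorem for flat chains holds (see \cite{Fl,Wh24}). It gives a chain $T$ of least mass with $\partial T=\partial T_0$, supported in the convex hull of $\spt T_0$. By assumption $T$ is a graph of multiplicity $g'$ in $B_{1/2}$.

For $0<t<\varepsilon$ let $\theta_t$ be the multiplicity of the projection of $T\restr\{y_1<t\}$ to $\R^m$. On $B^m_{1/4}$ it takes only the values $0$ and $g'$.
So the function $\|\theta_t-a\one_{B^m_2}\|$ is at least $\lambda$ on $B^m_{1/4}$ and vanishes outside $B^m_2$. By (F3) its variation is at most the mass of the slice of $T$ at $y_1=t$. By Poincar\'e's inequality almost every such slice has mass at least $c\lambda$.

Choose $\chi\in C_c^\infty((0,\varepsilon);[0,1])$ with $\chi=1$ on $[\varepsilon/3,2\varepsilon/3]$ and $|\chi'|\le C/\varepsilon$. Let $\tau$ be the tilt with respect to $\R^m$. Testing stationarity with $\chi(y_1)^2(x,0)$ gives
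\[
m\int\chi^2\d V\le\int\tau^2+\frac C\varepsilon\chi\tau\d V\,,\qquad\text{hence}\qquad\int\chi^2\d V\le\frac C{\varepsilon^2}\int\tau^2\d V\,.
\]
By (F2) and the Cauchy--Schwarz inequality,
\[
c\varepsilon\lambda\le\int\chi\tau\d V\le\frac C\varepsilon\int\tau^2\d V\,.
\]
The projection to $\R^m$ has Jacobian at most $1-\tau^2/(2m)$. Therefore
\[
\|g'\|\hd^m(B^m_2)+c\varepsilon^2\lambda\le\mass T\le\mass{T_0}=(\|a\|+\|b\|)\hd^m(B^m_2)\,,
\]
with $c=c(d)$. This is \eqref{eq:cohesive} for a small $\kappa$.
\end{proof}

\section{Consequences}\label{sec:consequences}

We first return to the $h$-mass. The following classification includes the power costs of branched transport, the size, and costs with $h'(0)<\infty$ such as that of urban planning, for which minimizers need not be rectifiable.

\begin{corollary}[Classification of concave costs]\label{cor:concave}
Let $h$ be a concave cost and $g\in\R\setminus\{0\}$. The conclusion of Theorem~\ref{thm:main} holds for all sufficiently flat $h$-mass minimizers of total multiplicity $g$ if and only if $h$ is not linear on $[0,|g|]$.

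For $h(t)=t^\alpha$ with $0<\alpha<1$ there is $\varepsilon=\varepsilon(d,\alpha)>0$ with the following property. If $T$ is minimizing in $U$, then $z\in U\cap\spt T$ is regular if and only if $T$ is $\varepsilon$-flat in some ball $B_r(z)\subset U$.
\end{corollary}
\begin{proof}
Let $g>0$. Suppose that $h$ is linear on $[0,g]$. Two arbitrarily close parallel discs of multiplicity $g/2$, one above the other, then have the same $h$-mass as their projection. So they form a minimizer, and the conclusion fails.

Otherwise $h(g)<2h(g/2)$. Let $a+b=g'>0$ with $|a|\le|b|$. If $a\le0$, then $h(|a|)+h(b)-h(g')\ge h(|a|)$. If $a>0$, concavity gives
\[
h(g')-h(b)\le\frac{2a}{g'}\big(h(g')-h(g'/2)\big)\,,\qquad h(a)\ge\frac{2a}{g'}h(g'/2)\,.
\]
In both cases
\[
h(|a|)+h(b)-h(g')\ge\Big(2-\frac{h(g')}{h(g'/2)}\Big)h(|a|)\,.
\]
The factor in parentheses is continuous in $g'$ and positive at $g$. For $\kappa<1$, the inequality $h(|g'-g|)\le\kappa h(g)$ implies $|g'-g|\le\kappa g$. So $g$ is cohesive.
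For $h(t)=t^\alpha$ every $g\neq0$ is $(2-2^\alpha)$-cohesive, and the last claim follows from Theorem~\ref{thm:main}.
\end{proof}

To find flat balls we need to know that even a very light sheet occupies a definite area. The monotonicity formula only bounds the weighted area, so we first reweight the varifold by a Green function. For Green functions on stationary varifolds see also \cite{Gu}.

\begin{lemma}[Lower bound on the size]\label{lem:size}
Let $V$ be a stationary $m$-varifold in $B_r(z)$ whose weight $\mu$ is finite and concentrated on a Borel set $\Sigma$. If $z\in\spt\mu$, then $\hd^m(\Sigma\cap B_r(z))\ge c(d)r^m$.
\end{lemma}
\begin{proof}
Let $B_r(z)=B_1$, and write $\bar\varphi$ for the $\mu$-average of $\varphi$ over $B_{1/8}$. Testing stationarity with the field $\varphi^2z$ gives $\|\varphi\|_{L^2(\mu)}\le2\|\nabla_S\varphi\|_{L^2(V)}$ for $\varphi\in C_c^\infty(B_1)$.
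Let $\varphi_j\in C_c^\infty(B_1)$ be a minimizing sequence for $\frac12\int|\nabla_S\varphi|^2\d V-\bar\varphi$. Replacing it by $(\varphi_j^2+j^{-2})^{1/2}-j^{-1}$, we may assume $\varphi_j\ge0$.
By the parallelogram law $\nabla_S\varphi_j$ is a Cauchy sequence in $L^2(V)$, so $\varphi_j$ converges in $L^2(\mu)$ to some $\Gamma\ge0$. By stationarity and the minimizing property,
\begin{equation}\label{eq:green}
-\int\Gamma\,\Delta_S\varphi\d V=\lim_{j\to\infty}\int\langle\nabla_S\varphi_j,\nabla\varphi\rangle\d V=\bar\varphi
\end{equation}
for $\varphi\in C_c^\infty(B_1)$. This extends to $\varphi=1-|z|^2$, which is a limit of such functions in energy. Thus $\nu=\Gamma\mu$ has total mass at most $1/(2m)$.
A test function that equals $1$ on $B_{1/4}$ and is supported in $B_{1/2}$ shows $\nu(O)\ge c$ for $O=B_{1/2}\setminus B_{1/4}$.

Let $z_0\in O$ and $t\le\frac1{16}$. Let $\Psi$ vanish on $\partial B_{1/8}(z_0)$ and satisfy $\nabla\Psi=(z-z_0)(t^2+|z-z_0|^2)^{-m/2}$. Then
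\[
\Delta_S\Psi\ge mt^2(t^2+|z-z_0|^2)^{-m/2-1}\ge ct^{-m}\one_{B_t(z_0)}\,.
\]
Use \eqref{eq:green} with $\varphi=\vartheta\Psi$, where $\vartheta\in C_c^\infty(B_{1/8}(z_0))$ equals $1$ on $B_{1/16}(z_0)$. Here $\bar\varphi=0$, and $|\Delta_S\varphi|\le C$ outside $B_{1/16}(z_0)$. We obtain $\nu(B_t(z_0))\le Ct^m$.
Since $\nu$ is concentrated on $\Sigma$, it follows that $\hd^m(\Sigma\cap O)\ge c\,\nu(O)\ge c$.
\end{proof}

A chain has \emph{finite size} if $\mu$ is concentrated on a Borel set of finite $\hd^m$-measure. It is then rectifiable \cite[Cor.\,6.1]{Wh99}. So it is given by an oriented rectifiable set $\Sigma$ with $\hd^m(\Sigma)<\infty$ and a multiplicity $\theta:\Sigma\to G\setminus\{0\}$.

\begin{theorem}[Regularity almost everywhere]\label{thm:ae}
Let $T$ have finite size and be minimizing in $U$. Then $\hd^m(U\cap\spt T\setminus\Sigma)=0$, and $\hd^m$-almost every $z\in U\cap\Sigma$ at which $\theta(z)$ is cohesive is regular.

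In particular, let $h$ be a concave cost that is not linear near $0$. Then the singular set of an $h$-mass minimizer of finite size is a relatively closed $\hd^m$-null set.
\end{theorem}
\begin{proof}
The finite measure $\hd^m\restr\Sigma$ has $m$-density zero at $\hd^m$-almost every point outside $\Sigma$. By Lemma~\ref{lem:size} no such point lies in $U\cap\spt T$. This is the first claim.

Almost every $z\in U\cap\Sigma$ is a density point of one of the oriented $C^1$ manifolds covering $\Sigma$, say $\Sigma'$, and a Lebesgue point of $\theta$, so that
\[
\hd^m(B_r(z)\cap\Sigma\setminus\Sigma')=o(r^m)\,,\qquad\mass{(T-\theta(z)[\Sigma'])\restr B_r(z)}=o(r^m)\,.
\]
Let $P$ be the affine tangent plane of $\Sigma'$ at $z$, and fix a small $\varepsilon>0$. Suppose that $z'\in B_r(z)\cap\spt T$ has distance more than $\varepsilon r$ from $P$. For small $r$ the ball $B_{\varepsilon r/2}(z')$ misses $\Sigma'$, so it meets $\Sigma$ in measure $o(r^m)$. This contradicts Lemma~\ref{lem:size}.

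Hence $T$ is $\varepsilon$-flat in $B_r(z)$ for all small $r$. By the second relation above, its total multiplicity tends to $\theta(z)$ as $r\to0$. If $\theta(z)$ is cohesive, Remark~\ref{rem:cohesion} and Theorem~\ref{thm:main} show that $z$ is regular.
For the last claim, all nonzero multiplicities are cohesive by the proof of Corollary~\ref{cor:concave}.
\end{proof}

The assumption on the size cannot be dropped in this generality.

\begin{theorem}[A minimizer of infinite size]
There are a concave cost $h$ that is not linear near $0$ and an $h$-mass minimizing $1$-chain in $\R^2$ whose singular set contains a segment.
\end{theorem}
\begin{proof}
Let $h(t)=t-t^2$ on $[0,\frac14]$, continued with slope $\frac12$. For a small $c>0$ let $T$ consist of the segments $[-1,1]\times\{2^{-j}\}$ with multiplicities $t_j=c8^{-j}$, $j\ge1$. Every point of $(-1,1)\times\{0\}$ is singular, so it remains to prove minimality.

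A competitor with the same boundary can be projected into $Q=[-1,1]^2$. It is then the rotated gradient, restricted to $Q$, of a function $v\in BV_{\mathrm{loc}}(\R^2)$ that equals $\sum_{2^{-j}<y}t_j$ outside $Q$.
Its $h$-mass is the integral of $h$ of the jump plus $h'(0)=1$ times the diffuse mass \cite{BW,MW}. This does not increase if $v$ is truncated to $I=[0,\sum t_j]$. Let $\Gamma_t$ be the reduced boundary of $\{v>t\}$ in $Q$. By the coarea formula the $h$-mass is at least
\[
\int_I\hd^1(\Gamma_t)\d t-\int_I\int_I\hd^1(\Gamma_t\cap\Gamma_{t'})\d t\d t'\,.
\]
The exterior values of $v$ divide $I$ into intervals $I_j$ of length $t_j$. For almost every $t\in I_j$, the set $\Gamma_t$ contains a curve joining the endpoints of the $j$-th segment.
Write $\hd^1(\Gamma_t)=2+e(t)$. This curve stays within vertical distance $(e+e^2/4)^{1/2}$ of the segment, and the rest of $\Gamma_t$ has length at most $e(t)$.

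Let $t\in I_i$ and $t'\in I_j$ with $i\ne j$. The two segments have distance $l\ge2^{-j-1}$. Either $e(t)+e(t')\ge l^2/16$, or the two curves are disjoint. In both cases $\hd^1(\Gamma_t\cap\Gamma_{t'})\le Cl^{-2}(e(t)+e(t'))$.
For $i=j$ we use the bound $2+e(t)$. Since $\sum_j4^{j+1}t_j=4c$, the $h$-mass of the competitor is at least
\[
2\sum_j(t_j-t_j^2)+(1-Cc)\int_Ie\d t\,.
\]
For small $c$ this is no less than the $h$-mass of $T$.
\end{proof}

The example has $h'(0)<\infty$. We do not know whether minimizers for $h(t)=t^\alpha$ have locally finite size away from their boundary in every dimension and codimension. By Theorem~\ref{thm:ae}, a positive answer would make all of them analytic almost everywhere.

\end{document}
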